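\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\modcat}{\operatorname{mod}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Components of Auslander--Reiten quivers]
{Auslander--Reiten components and the second Brauer--Thrall conjecture for Artin algebras}
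\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 16G70; Secondary 16G60, 16G20}
\keywords{Auslander--Reiten quiver, connected component, Artin algebra, Brauer--Thrall conjecture, matrix problem}

\begin{abstract}
Let $A$ be a representation-infinite Artin algebra. We prove that its Auslander--Reiten quiver has infinitely many connected components. This is the full conjecture of Auslander, Reiten, and Smal\o, previously known for finite-dimensional algebras over perfect fields. The main step is a proof of the second Brauer--Thrall conjecture for all Artin algebras, including imperfect residue fields and mixed characteristic. The components are then distinguished by the division algebras $\End(X)/\rad\End(X)$, whose dimensions we show to be bounded on every component.
\end{abstract}

\maketitle

\section{Introduction}

The Auslander--Reiten quiver $\Gamma_A$ of an Artin algebra $A$ records the indecomposable finitely generated modules and the irreducible morphisms between them. If $A$ is connected and representation-finite, then $\Gamma_A$ is connected. Auslander, Reiten, and Smal\o{} predicted the opposite behavior in infinite type \cite[Conjecture~(3), p.~409]{ARS}.

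\begin{conjecture}\label{conj:ars}
The Auslander--Reiten quiver of a representation-infinite Artin algebra has infinitely many connected components.
\end{conjecture}

The classical cases are hereditary algebras \cite{DR,R78} and tame algebras over algebraically closed fields \cite{CB88}. Recently Chang and Tang \cite{CT} proved the conjecture for finite-dimensional algebras over perfect fields. We prove it in general and determine the number of components. Every Artin algebra is a finite product of algebras over local rings, so the following theorem covers all cases.

\begin{theorem}\label{thm:main}
Let $A$ be a representation-infinite Artin algebra over a commutative artinian local ring with residue field $k$. Then $\Gamma_A$ has exactly $\max\{\aleph_0,|k|\}$ connected components.
\end{theorem}

The argument of \cite{CT} starts from a one-parameter family of modules, supplied by the representation embeddings of \cite{B16,BPS}. The existence of such families is the second Brauer--Thrall conjecture. It is known over algebraically closed fields \cite{Ba85,B85} and over perfect fields \cite{BS}; its formulation for Artin algebras is due to Crawley-Boevey \cite[\S1.6]{CB91}, see also \cite{K13}. To our knowledge it has remained open over imperfect fields and in mixed characteristic. We therefore prove it first. Recall that the \emph{endolength} of a module is its length over its endomorphism ring.

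\begin{theorem}\label{thm:bt}
Let $A$ be as in Theorem~\ref{thm:main}. Then $A$ has infinitely many pairwise nonisomorphic finitely generated indecomposable modules of the same endolength. If $k$ is infinite, it has infinitely many of the same length.
\end{theorem}

By Smal\o's theorem \cite{S80}, infinitely many indecomposables of one length force the same for infinitely many lengths. By \cite[\S9.6]{CB92}, the first assertion is equivalent to the existence of a generic module. These two consequences are not used below.

The proof has three parts. The first replaces $A$ by a matrix problem over $k$, which disposes of mixed characteristic. The second shows that, over a separably closed field, a matrix problem with finitely many representations of each dimension is of finite type. It does not use the known cases of the conjecture. The third concerns components. An imperfect field may have too few automorphisms for the orbit argument of \cite{CT}. We show instead that the dimension of $\End(X)/\rad\End(X)$ is bounded on every component, while it is unbounded on our families whenever $k[T]$ has irreducible polynomials of unbounded degree. The remaining fields are handled by descent.

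Several ideas are adapted from earlier work. Reduction to vector space categories is the strategy of Nazarova and Roiter, see \cite{R80}. Section~\ref{sec:local} parallels the work of Roiter and Sergeichuk \cite{RS} on multiplicative bases over algebraically closed fields. Coverings and long lines underlie the proofs in \cite{Ba85,B85}. Proposition~\ref{prop:bricks} is a version of the separation criterion \cite{BL}, and Lemma~\ref{lem:lines} replaces Bongartz's classification of large sincere algebras \cite{B82}. The comparison of lengths in Section~\ref{sec:components} follows Ringel's treatment of wild hereditary algebras \cite{R78}, and the final base change follows \cite{CT}. We also mention that Chen, Chen, Wen, and Xia \cite{CCWX} recently settled Conjecture~(4) of \cite{ARS} for Artin algebras, using a different reduction to the residue field that depends on the hypothesis of that conjecture.

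The paper is organized as follows. Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:reduction} contains the reduction. Sections~\ref{sec:local} and~\ref{sec:finite} treat matrix problems. Theorem~\ref{thm:bt} is proved in Section~\ref{sec:families}, and Theorem~\ref{thm:main} in Section~\ref{sec:components}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Modules and Auslander--Reiten quivers}

Throughout, $A$ is an Artin algebra over a commutative artinian local ring with residue field $k$. Modules are finitely generated, and $\ell$ denotes length over the base ring. For an indecomposable object $X$, put
\[
D_X=\End(X)/\rad\End(X),\qquad \delta(X)=\dim_kD_X .
\]
The endolength of an indecomposable module $X$ is the integer $\ell(X)/\delta(X)$. The translations $\tau^{\pm1}$ preserve $\delta$ where they are defined.

There is an integer $\kappa$ such that the minimal left and right almost split maps at $X$ involve modules of length at most $\kappa\ell(X)$; compare \cite[Lemma~3.1]{CT}. For an arrow $X\to Y$ of $\Gamma_A$, let $a$ be the multiplicity of $X$ in the minimal right almost split map to $Y$, and $b$ the multiplicity of $Y$ in the minimal left almost split map from $X$. Then
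\begin{equation}\label{eq:valuation}
a\,\delta(X)=b\,\delta(Y),\qquad ab\le\kappa^2 .
\end{equation}

We use two facts about an exact sequence $0\to X\xrightarrow{f}Y\xrightarrow{g}Z\to0$, and their duals.
\begin{itemize}
\item[(A1)] If $f$ is irreducible, then for every $h:U\to Z$, either $h$ factors through $g$ or $g$ factors through $h$ \cite[V.5]{ARS}.
\item[(A2)] $\Hom(U,-)$ is exact on the sequence if and only if $\Hom(-,\tau U)$ is \cite[IV.4]{ARS}.
\end{itemize}

\subsection{Matrix problems}

A \emph{problem} over $k$ is a triple $\Pi=(\cC,L,F)$. Here $L$ is a finite-dimensional semisimple $k$-algebra; $\cC$ is a Hom-finite $k$-category with finitely many objects, pairwise nonisomorphic and with local endomorphism algebras; and $F:\cC\to\modcat L$ is a faithful $k$-linear functor. A \emph{representation} is a triple $(X,W,\varphi)$ with $X\in\add\cC$, $W\in\modcat L$, and $\varphi\in\Hom_L(FX,W)$. A morphism is a pair $(f,g)$ with $g\varphi=\varphi'F(f)$.

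If a functor $F$ is not faithful, we tacitly divide $\cC$ by its kernel. This removes finitely many indecomposable representations with $W=0$. It does not affect the isomorphism classes or the algebras $D_M$ of the others.

Representations are the modules over the triangular algebra $\Lambda$ formed from $\cC$, $F$, and $L$ whose restriction to $\cC$ is projective. By \cite{PS}, their category has almost split sequences: every indecomposable has a sink map and a source map, and the sink map of a nonprojective indecomposable ends an almost split sequence. The indecomposable projectives are $P_x=(x,Fx,1)$ for $x\in\cC$ and $(0,W,0)$ for $W$ simple.

The \emph{dimension vector} of $(X,W,\varphi)$ lists the multiplicities of the indecomposable summands of $X$ and $W$. We call $\Pi$ \emph{discrete} if there are finitely many isomorphism classes for each dimension vector. When $L$ is a field, we often replace $\varphi$ by its kernel $V\subseteq FX$. Discreteness then says that each $\Aut X$ has finitely many orbits of subspaces of $FX$. Hence it passes to full subcategories of $\cC$ and to subquotients of $F$.

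\subsection{Quadratic forms}

The \emph{Tits form} of $\Pi$ is
\[
q(X,W)=\dim_k\End X+\dim_k\End W-\dim_k\Hom_L(FX,W).
\]
Since $\End M$ is the kernel of a linear map $\End X\times\End W\to\Hom_L(FX,W)$, we have $q(M)\le\dim_k\End M$.

An integral quadratic form is \emph{weakly positive} if it is positive on all nonzero real vectors $d\ge0$. It suffices to test integral vectors, since a nonnegative real zero of minimal support would lie in the radical of the restricted form, which is a rational subspace. A weakly positive form is bounded by a given constant on only finitely many integral vectors $d\ge0$.

If $k$ is infinite and $\Pi$ is discrete, then $q$ is weakly positive. Indeed, the $k$-points of $\Hom_L(FX,W)$ are dense, so $\Aut X\times\Aut W$ has a dense orbit, and the scalars act trivially.

\section{Reduction to a matrix problem}\label{sec:reduction}

\begin{proposition}\label{prop:reduction}
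Let $A$ be representation-infinite. There are a problem $\Pi$ over $k$ of infinite type, a constant $c$, and an injection $Z\mapsto M_Z$ from all but finitely many isomorphism classes of indecomposable representations of $\Pi$ to those of indecomposable $A$-modules, such that
\[
\delta(M_Z)=\delta(Z),\qquad \ell(M_Z)\le c\dim_kZ .
\]
\end{proposition}

\begin{proof}
We may assume that $A$ is basic and that its proper quotients are representation-finite. Choose a minimal nonzero ideal $I\subseteq\rad A$. The radical annihilates $I$ on both sides, and $I=e'Ie$ for primitive idempotents $e,e'$. Thus $I$ is a bimodule over the corresponding division algebras $D'$ and $D$. Let $H$ be the hereditary $k$-algebra whose modules are triples $(V,T,\mu:I\otimes_DV\to T)$. For an $A$-module $M$ define the $H$-module
\[
\rho(M)=\bigl(eM/\{m\in eM\mid Im=0\},\ IM,\ \text{multiplication}\bigr).
\]
It has no simple direct summand, and it vanishes precisely when $IM=0$.

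For a nonsimple indecomposable $H$-module $\omega=(D^n,T,\mu)$, put $Q_\omega=(Ae)^n/\ker\mu$, where $\ker\mu\subseteq I^n$. Then $IQ_\omega=T$ and $\rho(Q_\omega)=\omega$. Lifting generators shows that
\begin{equation}\label{eq:lift}
\text{every morphism }\omega\to\rho(M)\text{ is induced by some }Q_\omega\to M .
\end{equation}
In particular $\End Q_\omega\to\End\omega$ is onto, and its kernel is nilpotent. The $H$-modules are the representations of a problem with one object. So if $H$ is representation-infinite, the map $\omega\mapsto Q_\omega$ proves the proposition.

Suppose that $H$ is representation-finite. By \cite{DR}, its nonsimple indecomposables $\omega_1,\dots,\omega_m$ have division rings as endomorphism rings, and can be ordered so that
\[
\Hom(\omega_j,\omega_i)=0=\Ext^1(\omega_i,\omega_j)\qquad(i<j).
\]
Let $\cX_j$ consist of the $M$ with $\rho(M)\in\add(\omega_1\oplus\dots\oplus\omega_j)$. Then $\cX_0=\modcat A/I$ is of finite type and $\cX_m=\modcat A$ is not. Take the first $j$ with $\cX_j$ of infinite type. Write
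\[
\cX=\cX_{j-1},\quad \omega=\omega_j=(V,T,\mu),\quad Q=Q_\omega,\quad \overline Q=Q/T,\quad L=\End\omega .
\]

Let $X\in\cX$, and consider an extension $0\to T\to Y\to X\to0$. Each $x\in eX$ with $Ix=0$ defines a map $I\to T$, $i\mapsto iy$, where $y\in eY$ lifts $x$. Let $E(X)\subseteq\Ext^1(X,T)$ consist of the classes for which all these maps have the form $\mu(-\otimes v)$ with $v\in V$. This is a subfunctor, stable under $L$. The class $\eta$ of $Q$ lies in $E(\overline Q)$. Put
\[
G(X)=E(X)/\eta\Hom(X,\overline Q)\ \subseteq\ \Ext^1(X,Q).
\]
The denominator is the kernel of $\Ext^1(X,T)\to\Ext^1(X,Q)$, so it is $L$-stable by \eqref{eq:lift}. Let $\Pi$ be the problem given by the indecomposables of $\cX$ and the $L$-dual of $G$. It is $k$-linear because $T$ is semisimple. Its representations are pairs $(X,\varepsilon)$ with $\varepsilon\in G(X)^v$, $v\ge0$.

We compare $\Pi$ with $\cX_j$. For $M\in\cX_j$, the trace of $\omega$ in $\rho(M)$ is a direct summand $\omega^v$, which determines a submodule $T^v\subseteq M$. We have $M/T^v\in\cX$, and the class of $M$ lies in $E(M/T^v)^v$. This defines an additive functor $\Psi$ from $\cX_j$ to representations of $\Pi$.

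Conversely, let $N(X,\varepsilon)$ be the extension of $X$ by $Q^v$ with class $\varepsilon$. By the definition of $E$, the module $\rho(N(X,\varepsilon))$ is an extension of $\rho(X)$ by $\omega^v$, which splits. So $N(X,\varepsilon)\in\cX_j$. By \eqref{eq:lift}, every morphism of representations lifts to a morphism of these extensions. Hence $N$ is additive and well defined on isomorphism classes. Moreover,
\[
\Psi N(X,\varepsilon)\simeq(X,\varepsilon)\oplus\overline Q^{\,v},\qquad
N\Psi(M)\simeq M\oplus\overline Q^{\,v},
\]
where objects of $\cX$ are viewed as representations with $v=0$. Indeed, $N(X,\varepsilon)/T^v=X\oplus\overline Q^{\,v}$, with class $(\varepsilon,\eta^v)$, and $\eta$ vanishes in $G$. For the second formula, \eqref{eq:lift} gives a map $Q^v\to M$ that is the identity on $T^v$. So $\eta^v$ is a pullback of the class of $M$, and an automorphism of $X\oplus\overline Q^{\,v}$ removes it.

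By the Krull--Schmidt theorem, $N$ and $\Psi$ induce inverse bijections between the indecomposable representations $Z$ with $v>0$ and the indecomposable modules $M_Z$ in $\cX_j$ outside $\cX$. The local rings $\End Z$ and $\End M_Z$ have the same image in $\End(\omega^v)$, so $\delta(M_Z)=\delta(Z)$. Finally $\ell(M_Z)\le\ell(X)+v\,\ell(Q)$.
\end{proof}

\section{The local structure of a discrete problem}\label{sec:local}

In this section $k$ is separably closed, and $\Pi=(\cC,L,F)$ is a discrete problem with $L$ a field. Every finite-dimensional division algebra over $k$ is then a purely inseparable field extension.

\subsection{Points and diagrams}

Let $x\in\cC$ and $J=\rad\End x$. The ring $L\otimes_kD_x$ is local. Let $K$ be its residue field, and put $a=[K:L]$ and $b=[K:D_x]$. Suppose that a layer $J^iFx/J^{i+1}Fx$ has length $n$ over $L\otimes_kD_x$. Its Tits form is a multiple of $(a/b)\xi^2+w^2-na\,\xi w$, so $n^2ab<4$. Thus the nonzero layers are simple, and the $J^iFx$ are the only subbimodules of $Fx$.

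We call these layers the \emph{points} of $x$, and denote the space of a point $s$ by $F_s$. Write $s\le s'$ if the subfunctor of $F$ generated by $s$ contains $s'$. This is a partial order, the points of each object form a chain, and subfunctors of $F$ correspond to upward closed sets of points. Call $x$ \emph{ordinary} if $ab=1$, and \emph{weak} otherwise. Fix $L$-linear splittings $Fx=\bigoplus_sF_s$.

A \emph{diagram} is a finite connected bipartite graph with black and white vertices, labeled as follows. Each black vertex carries an object, and each edge carries a point of the object at its black end. The points at a black vertex are distinct, and the points at a white vertex are pairwise incomparable. An edge is valued by the pair $(a,b)$ of its object.

\begin{lemma}\label{lem:diagram}
Every diagram is a Dynkin diagram.
\end{lemma}

\begin{proof}
A representation $U$ of the diagram consists of a $D_{x_i}$-space $U_i$ for each black vertex $i$, labeled $x_i$, and an $L$-subspace $U_j\subseteq\bigoplus F_s\otimes U_i$ for each white vertex $j$. The sum runs over the edges at $j$. If the diagram is not Dynkin, its Tits form is not weakly positive, so there are infinitely many nonisomorphic $U$ of some dimension.

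A pair $V\subseteq FX$ determines a representation $\Theta(X,V)$ of the diagram. At $i$, take the multiplicity space of $x_i$ in $X$. At $j$, let $N$ be the subfunctor generated by the points at $j$. These points are minimal in $N$, so $N(X)$ has the natural quotient $\bigoplus F_s\otimes\Theta_i$. Take the image of $V\cap N(X)$ in it.

Given $U$, let $X=\bigoplus_ix_i^{\dim U_i}$, and let $V$ be the sum of the $U_j$, embedded in $FX$ by the chosen splittings. Different edges use different coordinates of $FX$. So the coordinate inclusions and projections make $U$ a direct summand of $\Theta(X,V)$. Hence one pair $(X,V)$ arises from only finitely many $U$, up to isomorphism. This contradicts discreteness.
\end{proof}

Objects with two or three points are called \emph{doublets} and \emph{triplets}. The lemma has the following consequences.
\begin{itemize}
\item[(D1)] An object has at most three points, and a weak object has one (otherwise there is a diagram $\widetilde D_4$, or one with two nontrivially valued edges).
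\item[(D2)] Any two points belonging to triplets are comparable ($\widetilde D_6$).
\item[(D3)] No point is incomparable with all three points of a triplet ($\widetilde E_6$). No point of a doublet is incomparable with two points of a triplet ($\widetilde E_7$).
\item[(D4)] There is no \emph{closed zigzag}, that is, no cyclic sequence of pairs $(s_i,s_i')$ of distinct points of one object $x_i$, with $s_i'$ and $s_{i+1}$ incomparable ($\widetilde A_n$).
\end{itemize}

\subsection{Morphisms}

We view a morphism $x\to y$ as a matrix. Its \emph{cells} are the pairs $(s,s')$ of a point of $x$ and a point of $y$. A radical morphism is supported on the \emph{admissible} cells, those with $s<s'$. A cell is \emph{free} if every $L$-linear map supported on it is a radical morphism. A \emph{block} is a space of maps supported on two or three cells, which form an order-preserving partial bijection, and defined there by one $L$-linear equation with all coefficients nonzero.

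\begin{lemma}\label{lem:blocks}
Suppose that $x$ and $y$ are not both weak. Then $\rad\cC(x,y)$ is the direct sum of the free cells and at most one block. Every admissible cell is free or belongs to the block. If $x\ne y$, the cells of the block are \emph{corners}: they cease to be admissible when $s$ is raised within $x$, and also when $s'$ is lowered within $y$.
\end{lemma}

\begin{proof}
Number the points of $x$ and $y$ increasingly as $a_i$ and $b_j$, and write $(i,j)$ for $(a_i,b_j)$. Since $k$ is infinite, there are radical endomorphisms $t_x,t_y$ with nonzero entries on all cells joining consecutive points. For a doublet, $\rad\End x$ is a free cell. For a triplet, it contains the free cell $(a_1,a_3)$. Modulo this cell it is $L^2$ or the line spanned by $t_x$. This settles the case $x=y$.

Let $x\ne y$, and let $Q(i,j)$ be the set of cells $(i_1,j_1)$ with $i_1\le i$ and $j_1\ge j$. Suppose that a morphism is supported in $Q(i,j)$ and is nonzero at $(i,j)$. Multiplying it by lifts of scalars and by powers of $t_x,t_y$ shows that all cells of $Q(i,j)$ are free. Some morphism $f$ is nonzero at all corners. So the lemma holds if there is at most one corner.

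Otherwise $x$ and $y$ are ordinary. The corner entries of morphisms form an $L$-subspace $E$. It remains to show that the admissible cells other than corners are free, and that $E$ has codimension at most one.

Suppose that there are two corners $(i,j)$ and $(i',j')$, with $i<i'$ and $j<j'$. If $i=1$, then $ft_x$ shows that $Q(i'-1,j')$ is free. Modulo these cells, $t_yf$ is supported in a single quadrant, and it yields the remaining cells. The case where $b_{j'}$ is the last point of $y$ is symmetric. In the only other case, $x$ and $y$ are triplets with corners $(2,1)$ and $(3,2)$. Then $b_1<a_3$ by (D2), and $(b_1,a_3)$ is the only admissible cell from $y$ to $x$. If $g$ spans it, then $fgf$ shows that $Q(2,2)$ is free. Now $t_yf$ and $ft_x$ yield $(3,3)$ and $(1,1)$.

Suppose that the corners are $(1,1),(2,2),(3,3)$. Assume that $E$ is a line $L\gamma$. Choose generators of the points, denoted by the same letters. For $\lambda\in L^3$, let $V_\lambda\subseteq F(x\oplus y)$ be spanned by the three vectors $a_i+\lambda_ib_i$. The subfunctors generated by $a_1,a_2,a_3$ filter $F(x\oplus y)$ with factors $\langle a_i,b_i\rangle$, and $V_\lambda$ induces the line $L(a_i+\lambda_ib_i)$ in the $i$th factor. An automorphism changes these lines by $\lambda\mapsto\alpha\lambda+\beta\gamma$ with $\alpha,\beta\in L$. This leaves infinitely many orbits, a contradiction. Hence $\dim E\ge2$, and $E$ projects onto the first two or the last two coordinates. The maps $t_yf'$ or $f't_x$, for $f'\in\cC(x,y)$, together with $t_yft_x$, now yield $(1,2)$, $(2,3)$, and $(1,3)$.
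\end{proof}

\subsection{Scalars}

The category $\cC$ is only $k$-linear, and an ordinary object need not admit the scalars $L$ as endomorphisms. This can fail only for a triplet $x$ whose radical contains a block. For such an $x$, choose the basis $a_1$, $a_2=t_xa_1$, $a_3=t_xa_2$, and let $e_{ji}$ be the matrix unit sending $a_i$ to $a_j$. Then $t_x=e_{21}+e_{32}$, and
\[
\End x=\{\lambda+\partial_x(\lambda)e_{21}\mid\lambda\in L\}+\rad\End x
\]
for a $k$-linear map $\partial_x:L\to L$. Replace each such ring by $L+\rad\End x$, and leave all other morphisms unchanged. By Lemma~\ref{lem:blocks} this gives a problem $\Pi_0$, with the same radical and the same ordered set of points.

\begin{lemma}\label{lem:scalars}
The problems $\Pi$ and $\Pi_0$ have the same number of isomorphism classes in every dimension vector. Hence $\Pi_0$ is discrete, and $\Pi$ is of finite type if $\Pi_0$ is.
\end{lemma}

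\begin{proof}
Fix a triplet $x$ as above. Let $N$ be the set of points $s$ for which $(s,a_3)$ is not free. A morphism with image in the single point $a_3$ has no block component. Composing morphisms therefore shows that $N$ is upward closed, so it defines a subfunctor. By Lemma~\ref{lem:blocks}, $a_2$ is a minimal point of $N$.

We claim that $(a_1,s)$ is free for all $s\in N$ other than $a_2$. This is clear if $s>a_2$. Otherwise $s$ is incomparable with $a_2$. Suppose that neither $(a_1,s)$ nor $(s,a_3)$ is free. By (D3), one of them is admissible, hence lies in a block. By (D2), $s$ then belongs to a doublet. By (D3) again, both cells lie in blocks. The first block forces $s$ to be the lower point of its doublet, and the second forces it to be the upper point. This proves the claim.

For $V\subseteq FX$, let $G_x(V)$ be the space of $a_2$-coordinates of $V\cap N(X)$. It is a subspace of the multiplicity space $L^n$ of $x$, preserved by the morphisms of both problems. Let $V'\subseteq FX$ be another subspace, and let $\phi\in M_n(L)$ send $G_x(V)$ into $G_x(V')$. We construct
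\begin{equation}\label{eq:correction}
h\in e_{21}\otimes\phi+\rad\End X\quad\text{with}\quad hV\subseteq V'.
\end{equation}
Write $\phi$ as the sum of a map with image in $G_x(V')$ and a map vanishing on $G_x(V)$, and treat the summands separately. In the first case, send $a_1\otimes u$ linearly to a lift of $a_2\otimes\phi(u)$ in $V'\cap N(X)$, and send all other coordinates to zero. By the claim, this map has the required form. In the second case, $e_{32}\otimes\phi$ vanishes on $V\cap N(X)$. So it agrees on $V$ with a map supported on the free cells $(s,a_3)$, $s\notin N$. The difference kills $V$, and its negative has the required form because $e_{32}\equiv-e_{21}$ modulo the radical.

In either problem, every subspace is equivalent to one for which all the spaces $G_x(V)$ are defined over $k$. Let $V,V'$ be of this kind. Let $g$ be an automorphism of $X$ in one of the problems with $gV=V'$, and let $g_x\in M_n(L)$ be its scalar part at $x$. Since $\partial_x$ is $k$-linear, $\partial_x(g_x)$ sends $G_x(V)$ into $G_x(V')$. Add to $g$ the maps \eqref{eq:correction} for $\phi=\pm\partial_x(g_x)$. The result is an automorphism in the other problem, and it carries $V$ to $V'$. Thus the numbers of isomorphism classes agree. By Krull--Schmidt, so do the numbers of indecomposables.
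\end{proof}

\section{Finiteness of discrete problems}\label{sec:finite}

\begin{theorem}\label{thm:discrete}
Every discrete problem over a separably closed field is of finite type.
\end{theorem}

Until the end of the proof, $\Pi$ is as in Section~\ref{sec:local}, and we assume $\Pi=\Pi_0$ by Lemma~\ref{lem:scalars}. Call an element of a block with exactly two nonzero entries a \emph{link}. Then $\cC$ is spanned by scalars, maps supported on one cell, and links.

\subsection{Unfoldings}

We shall consider problems of this shape over a product of copies of $L$. The factors are called \emph{peaks}, and each point lies at one peak. A \emph{grading} is an integer-valued function $\deg$ on the points such that $\deg s'-\deg s$ has the same value on the two cells $(s,s')$ of each link. It makes $\Lambda$ a $\Z$-graded algebra. A grading is \emph{trivial} if there are functions $g$ on objects and $h$ on peaks with $\deg s=g(x)+h(v)$ for every point $s$ of $x$ at $v$.

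The \emph{covering} defined by a grading has objects $(x,n)$ and peaks $(v,n)$, for $n\in\Z$. If $s$ is a point of $x$ at $v$, the corresponding point of $(x,n)$ lies at $(v,n+\deg s)$. The morphisms are the homogeneous morphisms that respect these peaks. Representations of the covering are the graded representations of the given problem.

An \emph{unfolding} of $\Pi$ is a finite problem obtained by repeatedly passing to coverings and discarding objects and unused peaks. In an unfolding, the points at one peak lie over distinct points of $\Pi$, and they are ordered in the same way. Morphisms are described by free cells and blocks as before.

By \cite[Theorems~3.2 and~4.1]{GG}, an indecomposable graded module is indecomposable as a module, and is determined up to shift by the underlying module. Therefore unfoldings are discrete, and their Tits forms are weakly positive.

\begin{lemma}\label{lem:lifting}
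Every indecomposable representation $M=(X,W,\varphi)$ of $\Pi$ with $X\neq0$ lifts to an indecomposable representation of an unfolding all of whose gradings are trivial. The lift has the same sum of entries in its dimension vector.
\end{lemma}

\begin{proof}
We first show that a representation $M$ of an unfolding can be graded with respect to any grading. For $c\in k^\times$, let $\theta_c$ be the automorphism of $\Lambda$ that multiplies degree $n$ by $c^n$. By discreteness, the $c$ for which twisting by $\theta_c$ fixes the isomorphism class of $M$ form a subgroup of finite index. This subgroup has elements of arbitrarily large or infinite order.

For such a $c$, choose a $\theta_c$-semilinear bijection of $M$. Since $k$ is separably closed, each of its primary components $M_\gamma$ has a single eigenvalue $\gamma\in\overline k^\times$. Degree $n$ sends $M_\gamma$ into $M_{c^n\gamma}$. If the order of $c$ is large compared with $\dim M$ and the degrees in $\Lambda$, the exponents of the eigenvalues in each coset of $\langle c\rangle$ lift compatibly to $\Z$. This grades $M$.

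Now keep only the objects occurring in $M$ and their peaks. If there is a nontrivial grading, lift $M$ to the covering and restrict in the same way. The new objects and peaks map onto the old ones. They do not map bijectively, since otherwise the grading would be trivial. Their number is at most four times the number of indecomposable summands of $X$, so the process stops.
\end{proof}

Fix an unfolding $\Sigma$. Choose a set $\cB$ of links, of least cardinality, that generates its category together with the scalars and the maps supported on one cell. A function on points is a grading as soon as it satisfies the condition for the links in $\cB$. Each link has two source points and two target points.

\begin{lemma}\label{lem:forest}
For each object $x$, the source pairs of the members of $\cB$ starting at $x$ are the edges of a forest on the points of $x$. The same holds for the target pairs of the members ending at $x$.
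\end{lemma}

\begin{proof}
The two assertions are symmetric, so we prove the first. A cycle has length two or three. Let $\alpha,\beta$ be consecutive links in it, with cells $(a,b)$ and $(a,c)$ at a common source point.

Suppose that $b\le c$. If $b=c$, put $\beta'=\alpha$. If $b<c$, put $\beta'=\gamma\alpha\in\rad^2$, where $\gamma$ is a link or a one-cell map that is nonzero at $(b,c)$. The map $\beta'$ has at most two nonzero entries, including one at $(a,c)$. Hence it is a link in the block of $\beta$, with the same source pair as $\alpha$.

If the cycle has length two, $\beta$ is a multiple of $\beta'$, so it is redundant, contrary to minimality. If the cycle has length three, $\beta$ and $\beta'$ span a block with three cells. We may then replace $\beta$ by the link of this block on the third pair of points. This gives another minimal set $\cB$ containing a cycle of length two.

Thus, possibly after this replacement, we have a cycle in which $b$ and $c$ are incomparable at every common source point. The target pairs then give a closed zigzag in $\Pi$, contradicting (D4).
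\end{proof}

Call an object a \emph{sink} if no nonzero radical morphism starts at it.

\begin{lemma}\label{lem:acyclic}
If $x$ is a sink of $\Sigma$, every grading of $\Sigma\setminus\{x\}$ extends to $\Sigma$. If all gradings of $\Sigma$ are trivial, then the category of $\Sigma$ has no oriented cycle of nonzero radical morphisms.
\end{lemma}

\begin{proof}
The new conditions in the first assertion prescribe differences of degrees along the edges of a forest. So they can be solved.

Suppose that there is a cycle. The objects from which no cycle can be reached can be deleted one at a time as sinks. By the first assertion, it suffices to find a nontrivial grading when no object is a sink and every peak is used.

Let $c_x$ be the number of components of the forest of source pairs at $x$. Let $m_x$ be the number of points of $x$ that are maximal at their peak. Such points are isolated in the forest, and $x$ also has a nonmaximal point. Thus $c_x\ge1+m_x$. The group of gradings therefore has rank at least
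\[
\#\{\text{points}\}-|\cB|=\sum_xc_x\ \ge\ \#\{\text{objects}\}+\#\{\text{peaks}\}.
\]
The trivial gradings have smaller rank, since adding a constant to $g$ and subtracting it from $h$ changes nothing.
\end{proof}

\subsection{Unfoldings with trivial gradings}

For an unfolding $\Sigma$, put $\cP_0=\varnothing$. Let $\cP_{n+1}$ consist of the indecomposable representations whose sink map starts in $\add\cP_n$, and put $\cP(\Sigma)=\bigcup_n\cP_n$. If $Y\to Z$ is a nonzero radical morphism between indecomposables and $Z\in\cP_{n+1}$, induction gives $Y\in\cP_n$. So $\cP(\Sigma)$ is closed under predecessors and contains no cycle, and its members have division rings as endomorphism rings.

\begin{proposition}\label{prop:bricks}
If all gradings of $\Sigma$ are trivial, then every indecomposable representation lies in $\cP(\Sigma)$. Its endomorphism ring is $L$ or one of the fields $D_x$.
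\end{proposition}

\begin{proof}
We use induction on the number of objects, the case of no objects being clear. By Lemma~\ref{lem:acyclic}, $\End y=D_y$ for every object $y$. Let $\iota:X_y\to y$ be a minimal morphism through which all radical morphisms to $y$ factor, and put $R_y=(X_y,Fy,F\iota)$. Then $(\iota,1):R_y\to P_y$ is the sink map. By minimality and faithfulness, no summand of $R_y$ has $W=0$.

Let $x$ be any sink and $\Sigma'=\Sigma\setminus\{x\}$. All gradings of $\Sigma'$ are trivial by Lemma~\ref{lem:acyclic}, so the proposition holds for $\Sigma'$.

\emph{Step 1. Nonisomorphic indecomposable summands of $R_x$ lie in different connected components of $\Sigma'$.}
Suppose that $x$ is weak. Then $Fx$ is simple under the actions of $L$ and $\End R_x$, because $D_x$ lifts to $R_x$. Hence $R_x$ has only one isomorphism class of summands.

Suppose that $x$ is ordinary. Its points lie at distinct peaks, so a decomposition of $R_x$ partitions them. Give degree $1$ to the points belonging to one indecomposable summand, and degree $0$ to all other points of $\Sigma$. This is a grading, since every radical morphism to $x$ factors through $X_x$. Write it as $g+h$. The function $h$ is constant on each component of $\Sigma'$, and it separates the peaks of the chosen summand from the other peaks of $x$. This proves the step.

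\emph{Step 2. We have $P_x\in\cP(\Sigma)$.}
Let $Z$ be a summand of $R_x$ or a predecessor of one in $\Sigma'$. It suffices to show that the sink map of $Z$ in $\Sigma'$ is also a sink map in $\Sigma$. For projective $Z$ this follows from the explicit description, since $x$ is a sink. Otherwise let $0\to Z'\to E\to Z\to0$ be the almost split sequence in $\Sigma'$. Step~1 and the absence of cycles give $\Hom(R_x,Z')=0$.

Let $(f,g):M\to Z$ be a morphism that is not a split epimorphism, with $M=(X\oplus x^n,W,\varphi)$ and $x$ not occurring in $X$. Then $f$ vanishes on $x^n$, and $g\varphi$ vanishes on $Fx^n$. Replace $x^n$ by $X_x^n$ using $\iota$. This gives a representation $M_1$ of $\Sigma'$ and morphisms $R_x^n\to M_1\to M$ whose composite with $(f,g)$ is zero.

The morphism $M_1\to Z$ is not a split epimorphism, so it lifts to some $(f_1,g_1):M_1\to E$. The restriction of this lift to $R_x^n$ factors through $Z'$, hence is zero. Thus $g_1\varphi$ vanishes on $Fx^n$. Extending $f_1|_X$ by zero on $x^n$ gives a lift $M\to E$ of $(f,g)$.

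\emph{Step 3.}
Every $P_y$ equals or precedes $P_x$ for some sink $x$. So all projectives lie in $\cP(\Sigma)$. We show by induction on $n$ that if $Y\in\cP_n$ and $Y\to Z$ is irreducible, then $Z\in\cP(\Sigma)$. We may assume that $Z$ is not projective. Then $\tau Z\in\cP_{n-1}$, and the induction hypothesis applies to all summands of the middle term of the almost split sequence ending at $Z$.

Every member of $\cP(\Sigma)$ is a translate of a projective. So its endomorphism ring is $L$ or some $D_x$, and $q$ is bounded on $\cP(\Sigma)$. Weak positivity and discreteness show that $\cP(\Sigma)$ is finite. Any indecomposable $M$ receives a nonzero map from a projective. Choose a last $Y\in\cP(\Sigma)$ with $\Hom(Y,M)\ne0$. Factoring through the source map of $Y$ shows that $M\simeq Y$.
\end{proof}

\subsection{Long lines}

Let $q$ be an integral quadratic form with basis vectors $e_i$, which we call vertices. Put $(u,v)=q(u+v)-q(u)-q(v)$. Distinct vertices are \emph{adjacent} if their pairing is nonzero. A \emph{line} is a sequence of distinct vertices on which $q$ has a common value $f$, such that consecutive vertices have pairing $-f$ and no others are adjacent.

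\begin{lemma}\label{lem:lines}
Let $c$ be a positive integer and let $q$ be weakly positive. Assume that $q(e_i)$ divides $(e_i,e_j)$ and $|(e_i,e_j)|\le c$ for all $i,j$. Assume also that each vertex is adjacent to at most $c$ others, and that each line has fewer than $c$ vertices. Then the integral vectors $d\ge0$ with $q(d)\le c$ have coordinate sum bounded in terms of $c$.
\end{lemma}

\begin{proof}
A \emph{fork} is a vector $\beta=b+e$, where $b=e_1+\dots+e_r$ is the sum of a line, and $e$ is another vertex with $(b,e)<0$ that does not prolong the line at either end.

\emph{Step 1. Let $\beta$ be a fork, and let $d$ be integral with $m=(d,\beta)>0$. There is a real vector $z\le\beta$, supported on the fork, with $q(d-z)\le q(d)-m/2$.}

Put $f=q(b)$, and suppose first that $q(e)=f$. Weak positivity gives $(b,e)=-f$, so $q(\beta)=f$. If $m\ge2f$, take $z=\beta$. Otherwise $m=f$. For $1\le i<r$, weak positivity shows that $(e,e_1+\dots+e_i)$ is $0$ or $-f$. Both values occur, say $0$ at $i$ and $-f$ at $j$, because $e$ does not prolong the line. The three vectors
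\[
e,\qquad e_1+\dots+e_i,\qquad e_{j+1}+\dots+e_r
\]
are pairwise orthogonal. Each of them satisfies $0\le\alpha\le\beta$ and $q(\alpha)=(\beta,\alpha)=f$. If two of them, $\alpha$ and $\alpha'$, pair nontrivially with $d$, take $z=(\pm\alpha\pm\alpha')/2$ with the signs of these pairings. Otherwise two of them are orthogonal to $d$, and we take $z=\beta-(\alpha+\alpha')/2$. In both cases $q$ drops by at least $f/2$.

Suppose that $q(e)\ne f$. By divisibility and weak positivity we can write $\{b,e\}=\{u,w\}$, with
\[
q(u)=g,\qquad q(w)=pg=-(u,w),\qquad p\in\{2,3\}.
\]
Then $q(\beta)=g$. If $m\ge2g$, take $z=\beta$. If $m=g$ and $(d,w)\ne0$, take $z=\pm w/2$; then $q$ drops by at least $pg/4$. If $m=g$ and $(d,w)=0$, take $z=u+w/2$; then $q$ drops by $pg/4$.

\emph{Step 2. If $q(d)\le c$, the support of $d$ contains at most $c$ pairwise disjoint and nonadjacent forks.}

Suppose that it contains such forks $\beta_1,\dots,\beta_N$ with $N>c$. Among the integral vectors $d'\ge\sum\beta_i$, choose one minimizing $q$, and then the coordinate sum. Whenever $d'-e_v\ge\sum\beta_i$, minimality and divisibility give $(d',e_v)\le0$. Therefore
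\[
2q(d')=\sum_vd'_v\,(d',e_v)\le\sum_i(d',\beta_i).
\]
Apply Step~1 to each fork with $(d',\beta_i)>0$, and add the resulting mutually orthogonal vectors. We obtain $z\le d'$ with $q(d'-z)\le0$, so $d'=z$. Thus $d'$ is supported on the forks, and $q(d')\ge N>c$. This is a contradiction.

\emph{Step 3.}
Let $q(d)\le c$. Call a vertex $e_v$ of the support \emph{singular} if $(d,e_v)\neq0$. Changing $d$ by $\pm e_v/2$ then lowers $q$ by at least $1/4$. So at most $4c$ singular vertices are pairwise nonadjacent, and their total number is bounded.

Take a vertex of the support at distance more than $c$ from all singular vertices. Let $b$ be the sum of a longest line through it within the support. Then $(b,d)=0$. The pairings of $b$ with its own vertices are nonnegative and not all zero. So $(b,e)<0$ for some other vertex $e$ of the support. By maximality, $b+e$ is a fork, and it lies within distance $c$ of the chosen vertex.

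A sufficiently large support would therefore contradict Step~2. Hence the support has bounded size. Only finitely many forms can occur on it, and each is weakly positive.
\end{proof}

\subsection{Proof of finiteness}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
Suppose first that $L$ is a field. Lift an indecomposable representation to an unfolding $\Sigma$ as in Lemma~\ref{lem:lifting}. By Proposition~\ref{prop:bricks}, the Tits form of $\Sigma$ takes a value on the lift that is bounded in terms of $\Pi$.

We check the hypotheses of Lemma~\ref{lem:lines}, with a constant depending only on $\Pi$. Divisibility holds because all objects of $\Sigma$ have fields as endomorphism rings. Each object has at most three points, and each peak carries at most as many points as $\Pi$ has. This bounds the coefficients and the number of adjacent vertices.

Negative pairings occur only between an object and a peak. So a line alternates between objects and peaks. Two objects of the line next to the same peak are not adjacent, so their points at that peak are incomparable. A sufficiently long line would repeat a point of $\Pi$ and give a closed zigzag, contrary to (D4).

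Hence the indecomposables of $\Pi$ have bounded dimension, and by discreteness there are finitely many.

In general, we may assume that $L$ is a product of $r$ fields, and use induction on $r$. The problem for the first $r-1$ factors is discrete, hence of finite type. Its indecomposable representations are the objects of a problem over the last factor, whose representations are those of $\Pi$. The first case applies to this problem.
\end{proof}

\section{Families of indecomposable modules}\label{sec:families}

The field $k$ is now arbitrary.

\begin{proposition}\label{prop:curve}
Let $\Pi$ be a problem over $k$ of infinite type. There are a smooth affine curve over $k$, a constant $c$, and a finite-to-one map $\lambda\mapsto Z_\lambda$ from almost all closed points of the curve to isomorphism classes of indecomposable representations, such that
\[
c^{-1}\deg\lambda\ \le\ \dim_kZ_\lambda\ \le\ c\min\{\deg\lambda,\ \delta(Z_\lambda)\}.
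\]
\end{proposition}

\begin{proof}
Extend scalars to a separable closure $k^s$. By the Noether--Deuring theorem, the problem remains of infinite type. By Theorem~\ref{thm:discrete}, it has infinitely many nonisomorphic representations with the same $X$ and $W$. These are $k^s$-points of the affine space $\Hom(FX,W)$. They lie in distinct geometric orbits, again by Noether--Deuring.

Let $Y$ be a minimal closed subset containing infinitely many of these points. It is irreducible and these points are dense in it. So $Y$ is generically smooth, and it meets each orbit in a subset of smaller dimension. Shrink $Y$ so that it is affine, the orbit dimension is constant on it, and it has an \'etale map $\pi$ to an affine space.

Fix a $k^s$-point $z\in Y$. Choose a line through $\pi(z)$ that is not contained in the closure of the image under $\pi$ of the points of $Y$ isomorphic to $z$. The component through $z$ of its preimage is a smooth curve. No nonempty open subset of this curve lies in one orbit. Otherwise $z$ would lie in the closure of that orbit, and hence, by dimension, in the orbit itself, contrary to the choice of the line.

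These data descend to a finite separable extension $k_1$ of $k$, over which the curve is geometrically connected. Write the curve as $\Spec B$, and regard it as a smooth curve over $k$. We obtain a $\Lambda\otimes_kB$-module $\mathcal M$, free of some rank $d$ over $B$. Its closed fibers $M_\lambda$, viewed over $k$, are representations of $\Pi$.

Fix a $k$-basis of $\Lambda$. For a $\Lambda$-module $Z$, let $\cK(Z)$ be the cokernel of the $B$-linear map
\[
\Hom_k(Z,\mathcal M)\longrightarrow\bigoplus_a\Hom_k(Z,\mathcal M),\qquad u\longmapsto(au-ua)_a,
\]
where $a$ runs through the basis. It is additive in $Z$. If $\cK(Z)$ has torsion at $\lambda$, then a nonzero minor of size at most $d\dim Z$ vanishes at $\lambda$. The entries of the matrix lie in a fixed finite-dimensional subspace of $B$. So there are finitely many such $\lambda$, and each satisfies $\deg\lambda\le c\dim Z$, with $c$ independent of $Z$.

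We claim that $\cK(M_\lambda)$ has torsion at $\lambda$ for almost all $\lambda$. Use the same matrix with the generic family in both variables. Its cokernel is a module $\cK$ over the regular ring $B\otimes_kB$, and $\cK(M_\lambda)\simeq k(\lambda)\otimes_B\cK$. The local ring at the generic point of the diagonal is a discrete valuation ring.

If $\cK$ were free there, the identity would lift from the diagonal to an invertible element of the kernel of the matrix. The two families would then be isomorphic on an open subset of $\Spec(B\otimes_{k_1}B)$, which we have excluded. So, on a neighborhood of that generic point, $\cK$ has a nonzero direct summand whose support is the diagonal. If $(\lambda,\lambda)$ lies in this neighborhood, the summand gives nonzero torsion in $\cK(M_\lambda)$ at $\lambda$. This proves the claim.

Choose an indecomposable summand $Z_\lambda$ of $M_\lambda$ such that $\cK(Z_\lambda)$ has torsion at $\lambda$. The map $\lambda\mapsto Z_\lambda$ is finite-to-one, and $\deg\lambda\le c\dim Z_\lambda$. Let $m$ be the multiplicity of $Z_\lambda$ in $M_\lambda$. The field $k(\lambda)$ acts on $M_\lambda$, hence on the multiplicity space $D_{Z_\lambda}^m$. Therefore
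\[
m\dim Z_\lambda\le d\deg\lambda\le d\,m\,\delta(Z_\lambda),
\]
which gives both upper bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bt}]
Combine Propositions~\ref{prop:reduction} and~\ref{prop:curve}. We obtain indecomposable $A$-modules $X_\lambda$, depending finite-to-one on almost all closed points of a curve, and a constant $c$ with
\begin{equation}\label{eq:family}
\ell(X_\lambda)\le c\,\delta(X_\lambda),\qquad
\ell(X_\lambda)\le c\deg\lambda,\qquad
\deg\lambda\le c\,\delta(X_\lambda).
\end{equation}
The first inequality bounds the endolengths. A nonconstant map from the curve to the affine line has cofinite image and fibers of bounded degree. So for infinite $k$ there are infinitely many closed points of bounded degree. The second inequality bounds the lengths of the corresponding modules.
\end{proof}

\section{Components}\label{sec:components}

\subsection{A local estimate}

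\begin{lemma}\label{lem:sign}
There is a constant $N_0$ with the following property. If $f:X\to Y$ is irreducible and $|\ell(Y)-\ell(X)|>N_0$, then each of the two numbers $\ell(\tau^{\pm1}Y)-\ell(\tau^{\pm1}X)$ is zero or has the sign of $\ell(Y)-\ell(X)$.
\end{lemma}

\begin{proof}
For a minimal projective presentation $P_1\to P_0\to Z\to0$ we have
\[
\ell(\tau Z)=\ell\Hom(Z,A)-\ell\Hom(P_0,A)+\ell\Hom(P_1,A).
\]
Let $S$ be a simple module with injective envelope $I_S$. The multiplicity of the projective cover of $S$ in $P_1$, minus its multiplicity in $P_0$, equals
\[
\frac{\ell\Ext^1(Z,S)-\ell\Hom(Z,S)}{\delta(S)}
=\frac{\ell\Hom(Z,I_S/S)-\ell\Hom(Z,I_S)}{\delta(S)} .
\]
Thus $\ell(\tau Z)$ is a fixed rational combination of finitely many functions $\ell\Hom(Z,U)$. Dually, $\ell(\tau^{-1}Z)$ is a combination of finitely many functions $\ell\Hom(U,Z)$. Let $N_0$ bound the lengths of all these modules $U$ and of the $\tau^{\pm1}U$.

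Suppose that $f$ is injective; the surjective case is dual. Its cokernel $Z$ is not a quotient of any module of length at most $N_0$. By (A1) and (A2), all the functors $\Hom(U,-)$ and $\Hom(-,U)$ above are exact on $0\to X\to Y\to Z\to0$. Hence $\ell(\tau^{\pm1}Y)-\ell(\tau^{\pm1}X)=\ell(\tau^{\pm1}Z)\ge0$.
\end{proof}

\begin{proposition}\label{prop:bounded}
For every Artin algebra, $\delta$ is bounded on each connected component of $\Gamma_A$.
\end{proposition}

\begin{proof}
By \eqref{eq:valuation}, there is $N$ such that the following holds whenever $\delta(X)>N$. Neither $X$ nor any of its neighbors has a projective or an injective in its $\tau$-orbit. Moreover, the values of $\delta$ on these orbits have a common divisor larger than $N_0$; one can take $\delta(X)/\gcd(\delta(X),(\kappa^2)!)$.

Fix such an $X$, with almost split sequence $0\to X\to E\to\tau^{-1}X\to0$. For a nonzero direct summand $E'$ of $E$ and $j\in\Z$, put
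\[
x_j=\ell(\tau^{-j}X),\qquad e_j'=\ell(\tau^{-j}E').
\]
The numbers $e'_j-x_j$ and $e'_j-x_{j+1}$ are length differences of irreducible maps. They are nonzero multiples of the common divisor. By Lemma~\ref{lem:sign}, the sign of each is independent of $j$. The two signs agree, since positive integers $x_j$ cannot be strictly monotone on all of $\Z$. Call $E'$ \emph{big} if this sign is positive, and \emph{small} otherwise.

The module $E$ is big. If $E=E'\oplus E''$ with both summands nonzero, then $x_j+x_{j+1}=e_j'+e_j''$, so exactly one of them is big. For an indecomposable summand $Y$, the almost split sequence starting at $\tau^{-j}Y$ gives
\[
\ell(\tau^{-j}Y)+\ell(\tau^{-j-1}Y)\ge x_{j+1}.
\]
Adding two such inequalities shows that every decomposable summand of $E$ is big.

Consequently there are two possibilities. Either $E$ has at most two indecomposable summands and exactly one of them is big, or it has three and all are small. In the second case we call the orbit of $X$ a \emph{branch}. In particular, a big indecomposable summand is unique and has multiplicity one. A small one has multiplicity one unless the orbit is a branch, where its multiplicity is at most three.

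Consider a path without repeated vertices in the graph of $\tau$-orbits, on which $\delta>N$. A step \emph{ascends} if it passes to a big summand, and \emph{descends} otherwise. The reverse of a descending step ascends, and big summands are unique. So once the path descends, it continues to descend. A branch can occur only at the top of the path. By \eqref{eq:valuation}, $\delta$ is unchanged along every edge not meeting a branch. It is multiplied by at most three on ascending to a branch, and divided by at most three on descending from one. Hence any two values of $\delta$ on the path differ by a factor of at most three.

If $\delta\le3\kappa^2N$ on a component, there is nothing to prove. Otherwise choose $X$ in it with $\delta(X)>3\kappa^2N$, and argue by induction along paths starting at its orbit. If the current orbit has $\delta\ge\delta(X)/3$, the next has $\delta>N$ by \eqref{eq:valuation}, so the preceding paragraph applies to the longer path. Thus $\delta(X)/3\le\delta\le3\delta(X)$ on the whole component.
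\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are at most $\max\{\aleph_0,|k|\}$ isomorphism classes of modules. The family $X_\lambda$ contains that many, and each component is countable because $\Gamma_A$ is locally finite. This proves the theorem for uncountable $k$. It remains to show that there are always infinitely many components.

Suppose first that $k[T]$ contains irreducible polynomials of arbitrarily large degree. Then the curve in \eqref{eq:family} has closed points of arbitrarily large degree, so $\delta(X_\lambda)$ is unbounded. By Proposition~\ref{prop:bounded}, these modules lie in infinitely many components. This covers every imperfect field, by means of the polynomials $T^{p^n}-a$ with $a\notin k^p$.

Now let $k$ be perfect. By Cohen's structure theorem, $A$ is a finite algebra over $W$, where $W=k$ in characteristic zero and $W$ is a truncated Witt ring $W_n(k)$ otherwise. Decompose $A$ into cyclic $W$-modules, and consider the finitely many structure constants with respect to their generators.

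Let $k_0\subseteq k$ be the perfect closure of the subfield generated by a transcendence basis over the prime field and by the coordinates of these constants. Then $k/k_0$ is separable algebraic. The ring $k_0[T]$ has irreducible polynomials of unbounded degree, because $k_0$ is the perfect closure of a finite extension of a purely transcendental extension of the prime field. With $W_0=k_0$ or $W_n(k_0)$, respectively, we have $A=W\otimes_{W_0}A_0$ for an Artin $W_0$-algebra $A_0$.

The ring $W$ is a directed union of finite free separable $W_0$-algebras. Hence every $A$-module is a direct summand of $W\otimes X$ for some $A_0$-module $X$. As in \cite[Section~5]{CT}, scalar extension commutes with $\Hom$ and with the categorical radical, since semisimple $k_0$-algebras remain semisimple over $k$. Thus every vertex of $\Gamma_A$ lies over a unique vertex of $\Gamma_{A_0}$, and this map on vertices is onto. In particular, $A_0$ is representation-infinite.

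Let $X'$ lie over $X$, and let $E\to X$ be minimal right almost split. By the same compatibility with the radical, every radical morphism to $X'$ factors through the radical morphism $W\otimes E\to X'$. So the source of any arrow to $X'$ is a summand of $W\otimes E$, and it lies over the source of an arrow to $X$. The map on vertices therefore induces a surjection from the components of $\Gamma_A$ to those of $\Gamma_{A_0}$. The latter are infinite in number by the first case.
\end{proof}

\end{document}
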